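\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,thmtools,thm-restate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\dm}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\e}{\epsilon}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Maximum diameter for a given spectral gap:\\ regular graphs and hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chung, Faber and Manteuffel (1994) proved that a $d$-regular graph of order $n$ whose nontrivial eigenvalues lie in $[-\lambda,\lambda]$ has diameter at most $(1+o(1))\log n/\arccosh(d/\lambda)$. We decide, for every $d\ge3$ and every $\lambda$ with $2\sqrt{d-1}<\lambda<d$, whether this bound is asymptotically sharp. It is sharp if and only if $\lambda=2\sqrt{k(d-k)}$ for an integer $k$. For all other $\lambda$ we obtain a smaller leading constant, and the new bound is attained up to an additive constant at a further explicit set of values of $\lambda$. We also determine the best constant in the Alon--Milman inequality (1985) for small algebraic connectivity $\mu$: the optimal coefficient of $\log n$ is asymptotic to $\sqrt{d/(2\mu)}$ for even $d$ and to $\sqrt{(d^2-1)/(2d\mu)}$ for odd $d$. Finally, we solve the same problem for closed hyperbolic surfaces with systole bounded below. There the spectral bound on the diameter is sharp only for the spectral gap $1/4$. In particular, there are such surfaces of genus $g\to\infty$ with spectral gap tending to $1/4$ and diameter $(2+o(1))\log g$, which is twice the minimum.
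\vspace{4mm}

\noindent{\bf AMS Mathematics Subject Classification\,(2020):} 05C50, 05C12, 05C48, 58J50
\end{abstract}

\section{Introduction}
Graphs are finite and simple unless stated otherwise, and logarithms are natural. Let $G$ be a connected $d$-regular graph of order $n$, with adjacency eigenvalues $d=\lambda_1>\lambda_2\ge\cdots\ge\lambda_n$. We write $\lambda(G)=\max\{\lambda_2,|\lambda_n|\}$. The {\em algebraic connectivity}, or {\em spectral gap}, of $G$ is $\mu(G)=d-\lambda_2$.

A spectral gap forces a logarithmic diameter. Alon and Milman \cite{AM} proved that
\begin{equation}\label{eq:AM}
\dm(G)\le2\left\lceil\sqrt{2d/\mu(G)}\,\log_2n\right\rceil .
\end{equation}
Improvements were given by Chung \cite{Chung} and Mohar \cite{Mohar}. The standard bound today comes from Chebyshev polynomials. It is due to Chung, Faber and Manteuffel \cite{CFM}, and for Ramanujan graphs to Lubotzky, Phillips and Sarnak \cite{LPS}: if $\lambda(G)\le\lambda<d$, then
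\begin{equation}\label{eq:CFM}
\dm(G)\le\frac{\arccosh(n-1)}{\arccosh(d/\lambda)}+1=\frac{\log n}{\arccosh(d/\lambda)}+O(1).
\end{equation}
This paper is concerned with the following question.

\begin{problem}\label{prob}\rm
For which $d$ and $\lambda$ is the coefficient of $\log n$ in \eqref{eq:CFM} best possible? What is the best constant in \eqref{eq:AM} when the spectral gap is small?
\end{problem}

By the Alon--Boppana theorem \cite{Nilli}, only $\lambda\ge2\sqrt{d-1}$ is of interest. The earlier results that we know of concern the lower end of this range. Kahale \cite{Kahale97} showed that \eqref{eq:CFM} is asymptotically attained by certain families with $\lambda(G)=2\sqrt{d-1}+o(1)$. Sardari \cite{Sardari} found families among the Ramanujan graphs of \cite{LPS} with diameter at least $\frac43\log_{d-1}n-O(1)$. Small regular graphs with the largest algebraic connectivity for their diameter were studied in \cite{Exoo}. We treat the whole interval $2\sqrt{d-1}<\lambda<d$.

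\subsection{Regular graphs with maximum diameter}
Let $D_d(n,\lambda)$ be the maximum diameter of a $d$-regular graph with at most $n$ vertices and $\lambda_2\le\lambda$, and put
$$c_d(\lambda)=\limsup_{n\to\infty}\frac{D_d(n,\lambda)}{\log n}.$$
The answer to the first question of Problem~\ref{prob} is an integrality condition.

\begin{restatable}{theorem}{thmsharp}\label{thm:sharp}
Let $d\ge3$ and $2\sqrt{d-1}<\lambda<d$. Then $c_d(\lambda)\le1/\arccosh(d/\lambda)$, with equality if and only if $\lambda=2\sqrt{k(d-k)}$ for an integer $k$.
\end{restatable}

This follows from an explicit improvement of \eqref{eq:CFM}. For $0<t\le\frac12\log(d-1)$, let $\theta$ be the fractional part of $d/(e^{2t}+1)$, and define
$$\Lambda_d(t)=\sqrt{d^2\sech^2t+4\theta(1-\theta)\sinh^2t}.$$
This is a continuous function of $t$. The bound \eqref{eq:CFM} corresponds to omitting the second term under the root.

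\begin{theorem}\label{thm:bound}
Let $d\ge3$ and $0<t\le\frac12\log(d-1)$ be fixed.
\begin{itemize}
\item[\rm(i)] Every connected $d$-regular graph of order $n$ with $\lambda_2\le\Lambda_d(t)$ has diameter at most $\frac1t\log n+O(1)$.
\item[\rm(ii)] Suppose that $e^{4t}=\frac{(d-k)(d-l)}{kl}$, where $k,l$ are positive integers with $l\in\{k,k+1\}$ and $3\le k+l<d$. Then
$$\Lambda_d(t)=\sqrt{k(d-l)}+\sqrt{l(d-k)},$$
and for every large $n$ with $dn$ even there is a $d$-regular graph $G$ of order $n$ with $\lambda(G)\le\Lambda_d(t)$ and $\dm(G)\ge\frac1t\log n-O(1)$.
\end{itemize}
\end{theorem}

For example, $c_4(\sqrt2+\sqrt6)=4/\log3\approx3.64$, whereas \eqref{eq:CFM} has the coefficient $3.78$ to two decimals. Part~(i) assumes a bound on $\lambda_2$ only, while part~(ii) controls $\lambda(G)$. Hence Theorem~\ref{thm:sharp} remains true if $\lambda_2$ is replaced by $\lambda(G)$ in the definition of $c_d$.

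The answer to the second question depends on the parity of the degree.

\begin{restatable}{theorem}{thmAM}\label{thm:AM}
For every $d\ge3$,
$$\lim_{\mu\to0^+}\sqrt\mu\;c_d(d-\mu)=
\begin{cases}\sqrt{d/2}&\text{if $d$ is even,}\\[1mm] \sqrt{(d^2-1)/(2d)}&\text{if $d$ is odd.}\end{cases}$$
\end{restatable}

\subsection{Hyperbolic surfaces with maximum diameter}
For a closed orientable hyperbolic surface $X$ of genus $g$, let $\mu(X)$ be the second smallest eigenvalue of its Laplacian. The {\em systole} of $X$ is the length of its shortest closed geodesic. A very short geodesic forces a large diameter, so we keep the systole bounded below. The counterpart of \eqref{eq:CFM}, due in its sharpest form to Friedman and Tillich \cite{FT}, then reads $\dm(X)\le(\log g+O(1))/\sqrt{\mu(X)}$.

Huber \cite{Huber} proved that $\mu(X)\le\frac14+o(1)$ as $g\to\infty$, and Hide and Magee \cite{HM} showed that $\frac14$ is attained in the limit. The least possible diameter is $(1+o(1))\log g$, by Budzinski, Curien and Petri \cite{BCP}. Under an optimal spectral gap, most distances are close to $\log g$ \cite{GK}, but the bound on the diameter is twice as large; see \cite{Steiner} for the arithmetic case. We show that this factor of $2$ cannot be reduced.

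\begin{restatable}{theorem}{thmsurf}\label{thm:surf}
Let $\mu>0$. If $X_j$ are closed hyperbolic surfaces with genera $g_j\to\infty$, systoles bounded below and $\mu(X_j)\to\mu$, then
$$\limsup_{j\to\infty}\frac{\dm(X_j)}{\log g_j}\le\frac1{\sqrt\mu}.$$
A sequence attaining equality exists if and only if $\mu=\frac14$.
\end{restatable}

What is new here is the statement on equality. The extremal surfaces are covers of the Bolza surface.

Section~\ref{sec:attach} shows how to complete a graph to a regular one without creating large eigenvalues. In Section~\ref{sec:balls} we study how slowly balls can grow and prove Theorem~\ref{thm:bound}. Theorems~\ref{thm:sharp} and \ref{thm:AM} are deduced in Section~\ref{sec:proofs}. Section~\ref{sec:surf} contains the proof of Theorem~\ref{thm:surf}.

\section{Graphs attached to an expander}\label{sec:attach}
The idea of planting a prescribed graph in a good expander goes back to Kahale \cite{Kahale95,Kahale97}, and was developed by Alon, Ganguly and Srivastava \cite{AGS} and by Alon and Wei \cite{AW}. We need a version that loses nothing in the eigenvalue and only a constant factor in the order.

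We use Friedman's theorem \cite{Friedman}: for fixed $d\ge3$ and $\e>0$, a uniformly random $d$-regular graph $Y$ of order $N$ satisfies $\lambda(Y)\le2\sqrt{d-1}+\e$ with probability tending to $1$. Call an edge {\em $K$-good} if the vertices within distance $K$ of it induce a tree. The expected number of cycles of any fixed length in $Y$ is bounded. So for fixed $K$, with probability tending to $1$, all but $o(N)$ edges are $K$-good.

\begin{theorem}\label{thm:attach}
Let $d\ge3$, $q=d-1$ and $2\sqrt q<\lambda<d$. There is a constant $C$ with the following property. Let $H$ be a graph of positive even order and maximum degree at most $d$, with a positive function $\phi$ on its vertices such that
\begin{equation}\label{eq:super}
\sum_{y\sim x}\frac{\phi(y)}{\phi(x)}+\frac{d-\deg_H(x)}{\sqrt q}\le\lambda\qquad\text{for all }x\in V(H).
\end{equation}
If $n\ge C|V(H)|$ and $dn$ is even, then $H$ is an induced subgraph of a connected $d$-regular graph $G$ of order $n$ with $\lambda(G)\le\lambda$.
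\end{theorem}
\begin{proof}
Choose $\e>0$ with $2\sqrt q+2\e\le\lambda$, and an integer $K$ with $d\left(1-\cos\frac\pi{2K}\right)\le\e$. The number $m=\sum_x(d-\deg_H(x))$ is even. If $C$ is large, there is a $d$-regular graph $Y$ of order $n-|V(H)|$ with $\lambda(Y)\le2\sqrt q+\e$ in which at least half of the edges are $K$-good. Again for $C$ large, we can greedily select $m/2$ good edges at pairwise distance at least $2K+2$.

Delete the selected edges, and join each of their $m$ endpoints to one vertex of $H$ so that all degrees become $d$. Let $G$ be the resulting graph and $A$ its adjacency matrix.

For $x\in V(Y)$, let $r(x)$ be the distance in $Y$ from $x$ to the set of these endpoints, and put $r=0$ on $H$. Let $\alpha=\frac\pi2\min\{r/K,1\}$. For a real function $f$ on $V(G)$, set $f_1=f\cos\alpha$ and $f_2=f\sin\alpha$. Then
$$\langle f,Af\rangle-\langle f_1,Af_1\rangle-\langle f_2,Af_2\rangle
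=2\sum_{xy\in E(G)}f(x)f(y)\bigl(1-\cos(\alpha(x)-\alpha(y))\bigr).$$
Only edges of $Y$ contribute to this sum. By the choice of $K$, the right-hand side is at most $\e\sum_{x\in V(Y)}f(x)^2$ in absolute value.

The function $f_1$ is supported on $\{r<K\}$. This set induces the graph $H$ with pendant trees, in which each vertex has one parent and at most $q$ children. On each edge $xy$ use
$$2|f_1(x)f_1(y)|\le wf_1(x)^2+w^{-1}f_1(y)^2,$$
with $w=\phi(y)/\phi(x)$ if $xy\in E(H)$, and $w=1/\sqrt q$ if $y$ is a child of $x$. By \eqref{eq:super},
$$|\langle f_1,Af_1\rangle|\le\lambda\sum_{x\in V(H)}f(x)^2+2\sqrt q\sum_{x\in V(Y)}f_1(x)^2.$$

The function $f_2$ vanishes on $\{r=0\}$, so its quadratic forms in $G$ and in $Y$ agree. Hence $\langle f_2,Af_2\rangle\ge-(2\sqrt q+\e)\|f_2\|^2$. If $\sum_xf_2(x)=0$, then also $\langle f_2,Af_2\rangle\le(2\sqrt q+\e)\|f_2\|^2$.

Adding these estimates gives $\langle f,Af\rangle\ge-\lambda\|f\|^2$ for all $f$, and $\langle f,Af\rangle\le\lambda\|f\|^2$ on a subspace of codimension one. By the min--max principle, $\lambda(G)\le\lambda$. Since $\lambda<d$, the graph $G$ is connected.
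\end{proof}

\section{Graphs with slowly growing balls}\label{sec:balls}
Throughout this section, $d\ge3$ and $0<t\le\frac12\log(d-1)$ are fixed, and $\Lambda=\Lambda_d(t)$. Put
$$\beta=\frac d{e^{2t}+1}\ge1,\qquad k=\lfloor\beta\rfloor,\qquad y_j=(d-j)e^{-t}+je^t\quad(j\in\mathbb R),$$
and let $S=y_k+y_{k+1}$. The function $j\mapsto y_j$ is linear with slope $2\sinh t$, and $y_\beta=d\sech t$. Therefore
\begin{equation}\label{eq:Lambda}
\Lambda^2=y_\beta^2+(y_\beta-y_k)(y_{k+1}-y_\beta)=Sy_\beta-y_ky_{k+1}.
\end{equation}

\subsection{The upper bound}
Exponential test functions are the classical way to relate growth and spectrum \cite{Brooks,Nilli,Fujiwara}. For such a function $f$ we estimate $\|Af\|$ rather than $\langle f,Af\rangle$. This takes into account that the number of neighbors of a vertex in the preceding layer is an integer.

\begin{lemma}\label{lem:point}
Let $a,b,c$ be non-negative integers with sum $d$. Put
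$$y=ae^{-t}+be^t+c,\qquad u=ae^{-t}-be^t,\qquad\Phi=y^2-\Lambda^2+Su\tanh t.$$
Then $\Phi\ge0$, and $\Phi>0$ if $b=0$.
\end{lemma}
\begin{proof}
We have $y\cosh t+u\sinh t=a+b+c\cosh t$, that is,
$$u\tanh t=y_\beta-y+c(1-\sech t).$$
Together with \eqref{eq:Lambda}, this gives
\begin{equation}\label{eq:Phi}
\Phi=(y-y_k)(y-y_{k+1})+Sc(1-\sech t).
\end{equation}
Note also that $y=y_b+c(1-e^{-t})$.

If $c=0$, then $\Phi=4(b-k)(b-k-1)\sinh^2t\ge0$. This is positive for $b=0$, because $k\ge1$.

Now let $c\ge1$. We show that $\Phi>0$. By \eqref{eq:Phi} we may assume that $y_k<y<y_{k+1}$. Then $b\le k$, so $y-y_k\le c(1-e^{-t})$, while $y_{k+1}-y<2\sinh t$. Since $1-\sech t=(e^t-1)(1-e^{-t})/(2\cosh t)$, we obtain
$$\Phi>\frac{c(1-e^{-t})}{2\cosh t}\Bigl(S(e^t-1)-(e^{2t}-e^{-2t})\Bigr).$$
As $d-1\ge e^{2t}$, we have $S\ge2y_1\ge4e^t$. On the other hand,
$$e^{2t}-e^{-2t}=(e^t-1)(e^t+1+e^{-t}+e^{-2t})\le4e^t(e^t-1).$$
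Hence $\Phi>0$.
\end{proof}

\begin{lemma}\label{lem:growth}
There is $\eta=\eta(d,t)>0$ with the following property. Let $v$ be a vertex of a $d$-regular graph and let $R\ge1$. If the subgraph induced by the ball of radius $R$ about $v$ has spectral radius at most $\Lambda$, then at least $\eta e^{2tR}$ vertices are at distance $R$ from $v$.
\end{lemma}
\begin{proof}
Let $A$ be the adjacency matrix of the ball, $\rho=\dist(v,\cdot)$ and $f=e^{-t\rho}$. Let $n_R$ be the number of vertices with $\rho=R$. For a vertex $x$ with $\rho(x)<R$, let $a$, $b$ and $c$ count its neighbors at distance $\rho(x)+1$, $\rho(x)-1$ and $\rho(x)$ from $v$, respectively. Define $y(x)$, $u(x)$ and $\Phi(x)$ as in Lemma~\ref{lem:point}. Then $(Af)(x)=y(x)f(x)$. From $\|Af\|\le\Lambda\|f\|$ we get
$$\sum_{\rho(x)<R}\bigl(y(x)^2-\Lambda^2\bigr)f(x)^2\le\Lambda^2n_Re^{-2tR}.$$

Next consider $\sum_{\rho(x)<R}u(x)f(x)^2$. An edge between the layers $i$ and $i+1$, with $i+1<R$, contributes $e^{-t}e^{-2ti}-e^te^{-2t(i+1)}=0$. Only the edges entering the last layer remain, so the sum is at most $dn_Re^{-t(2R-1)}$. By Lemma~\ref{lem:point},
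$$\Phi(v)\le\sum_{\rho(x)<R}\Phi(x)f(x)^2\le(\Lambda^2+Sde^t)\,n_Re^{-2tR}.$$
The vertex $v$ has $b=0$, and there are finitely many triples $(a,0,c)$. So $\Phi(v)$ is at least a positive constant depending only on $d$ and $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}\,{\rm(i)}]
Let $D\ge4$ be the diameter, and put $R=\lfloor D/2\rfloor-1$. The balls of radius $R$ about two vertices at distance $D$ are disjoint, and no edge joins them. By interlacing, one of them has spectral radius at most $\lambda_2\le\Lambda$. Lemma~\ref{lem:growth} gives $n\ge\eta e^{2tR}\ge\eta e^{t(D-3)}$.
\end{proof}

\subsection{The extremal graphs}
\begin{proof}[Proof of Theorem~\ref{thm:bound}\,{\rm(ii)}]
Put $\lambda=\sqrt{k(d-l)}+\sqrt{l(d-k)}$ and $z=e^{2t}$. We first check that $\Lambda=\lambda$. If $l=k$, then $\beta=k$ and $\Lambda=y_k=2\sqrt{k(d-k)}$.

If $l=k+1$, then $z$ lies strictly between $(d-l)/l$ and $(d-k)/k$. So $k=\lfloor\beta\rfloor$, in agreement with the notation of this section. From $klz^2=(d-k)(d-l)$ we find
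$$y_ky_l=2klz+k(d-l)+l(d-k)=\lambda^2$$
and
$$(z+1)\lambda^2=2kl(z^2-1)+d(k+l)(z+1)=d\bigl(2d-k-l+(k+l)z\bigr)=\tfrac12(z+1)Sy_\beta.$$
By \eqref{eq:Lambda}, $\Lambda^2=2\lambda^2-\lambda^2=\lambda^2$.

Since $k+l\ge3$, we have $z<d-1$, and so $\lambda\ge d\sech t>2\sqrt{d-1}$. Since $k+l<d$, the AM--GM inequality gives $\lambda<d$. Thus Theorem~\ref{thm:attach} is available for this $\lambda$.

We now construct a graph $T_R$ with layers $V_0,\ldots,V_R$. For $i\in\mathbb Z$, let $b_i=k$ if $i$ is odd and $b_i=l$ if $i$ is even. Note that $b_i\le d/2$. Define
$$n_0=d,\quad m_0=d^2,\qquad n_i=\lceil m_{i-1}/b_i\rceil,\quad m_i=dn_i-m_{i-1}\quad(i\ge1),$$
and let $|V_i|=n_i$. Then
$$m_{i-1}\le m_i\le\frac{d-b_i}{b_i}\,m_{i-1}+d.$$
The first inequality shows that $n_i\ge d$. The product of two consecutive ratios $(d-b_i)/b_i$ is $e^{4t}>1$, so the second shows that $m_i=O(e^{2ti})$. Hence $T_R$ has $O(e^{2tR})$ vertices.

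The edges are added one layer at a time. When the edges below $V_{i-1}$ are in place, the vertices of $V_{i-1}$ lack $m_{i-1}$ edges in total to reach degree $d$. Number these missing edges so that those at the same vertex are consecutive, and join the $j$th one to the vertex number $j\bmod n_i$ of $V_i$. No multiple edge arises, because $n_i\ge d$. Each vertex of $V_i$ receives at most $b_i$ edges. In the end, all vertices outside $V_R$ have degree $d$.

Let $\phi$ take the value $\phi_i>0$ on $V_i$, where
$$\frac{\phi_{i+1}}{\phi_i}=w_i:=\sqrt{\frac{b_{i+1}}{d-b_i}}.$$
We have $1/\sqrt{d-1}\le w_i<1$ for all $i\in\mathbb Z$. For a vertex of $V_i$ with $b\le b_i$ neighbors in the preceding layer, the left-hand side of \eqref{eq:super} is therefore at most
$$\frac b{w_{i-1}}+(d-b)w_i\le\frac{b_i}{w_{i-1}}+(d-b_i)w_i=\sqrt{b_i(d-b_{i-1})}+\sqrt{b_{i+1}(d-b_i)}=\lambda.$$

Apply Theorem~\ref{thm:attach} to the disjoint union $H$ of two copies of $T_R$, with $R$ as large as possible subject to $n\ge C|V(H)|$. Then $2tR\ge\log n-O(1)$. In the resulting graph, a path can leave a copy of $T_R$ only through its last layer. So the two copies of $V_0$ are at distance at least $2R\ge\frac1t\log n-O(1)$.
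\end{proof}

\section{Chung--Faber--Manteuffel and Alon--Milman bounds}\label{sec:proofs}
We can now answer both parts of Problem~\ref{prob}.

\thmsharp*
\begin{proof}
Let $t_0=\arccosh(d/\lambda)$, so that $0<t_0<\frac12\log(d-1)$. As $\Lambda_d(t_0)\ge\lambda$, Theorem~\ref{thm:bound}\,(i) gives $c_d(\lambda)\le1/t_0$.

The number $\beta=d/(e^{2t_0}+1)$ satisfies $1<\beta<d/2$ and $4\beta(d-\beta)=\lambda^2$. Thus $\lambda$ has the stated form exactly when $\beta$ is an integer. In that case, Theorem~\ref{thm:bound}\,(ii) with $k=l=\beta$ gives $c_d(\lambda)\ge1/t_0$. Otherwise $\Lambda_d(t_0)>\lambda$. By continuity, $\Lambda_d(t)\ge\lambda$ for some admissible $t>t_0$, and then $c_d(\lambda)\le1/t<1/t_0$.
\end{proof}

For Theorem~\ref{thm:AM} we stretch extremal graphs of large degree into $d$-regular graphs. For the rest of this section, let
$$k=\lfloor d/2\rfloor,\qquad l=\lceil d/2\rceil,\qquad\kappa=2kl/d,\qquad s=2d.$$
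The limit claimed in Theorem~\ref{thm:AM} is $\sqrt\kappa$.

Let $\Gamma$ be a connected $\Delta$-regular graph and $p$ an odd positive integer. Replace each edge of $\Gamma$ by a {\em chain} of $p+1$ layers with $s$ vertices each. Consecutive layers are joined by bipartite graphs that are alternately $k$-regular and $l$-regular, the first and the last being $k$-regular. For $v\in V(\Gamma)$, let $J_v$ be the union of the $\Delta$ end layers at $v$. Place a connected $l$-regular graph on $J_v$, which is possible since $l\ge2$ and $|J_v|=\Delta s$ is even and larger than $l$. The resulting graph $\Gamma[p]$ is connected and $d$-regular, and
\begin{equation}\label{eq:stretch}
|V(\Gamma[p])|=\tfrac12\Delta s(p+1)|V(\Gamma)|,\qquad\dm(\Gamma[p])\ge p\cdot\dm(\Gamma).
\end{equation}

In the next lemma a periodic chain is treated as a weighted path, and the bounded pieces $J_v$ turn out to be negligible. Estimates of this kind for path-like graphs were given by Abdi and Ghorbani \cite{AG}.

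\begin{lemma}\label{lem:stretch}
For fixed $d$ and $\Delta$, and uniformly in $\Gamma$ as $p\to\infty$,
$$\frac1{\sqrt{\mu(\Gamma[p])}}\le(1+o(1))\,p\left(\sqrt{\frac\Delta{2\kappa\,\mu(\Gamma)}}+\sqrt s\right).$$
\end{lemma}
\begin{proof}
Let $f$ be a unit Laplacian eigenvector of $\Gamma[p]$ for $\mu=\mu(\Gamma[p])$. Let $E_e$ and $E_v$ be the sums of $(f(x)-f(y))^2$ over the edges $xy$ of the chain of $e$ and of $J_v$, respectively. For $e=uv$, put $E'_e=E_e+(E_u+E_v)/\Delta$. Then $\sum_eE'_e=\mu$.

Let $h(v)$ be the value of $f$ at a fixed vertex of $J_v$. Cauchy--Schwarz along a path in $J_v$ gives
\begin{equation}\label{eq:junction}
(f(x)-h(v))^2\le\Delta^2s\cdot E_v/\Delta\qquad(x\in J_v).
\end{equation}
The difference of the means of $f$ on two consecutive layers equals the mean of $f(x)-f(y)$ over the edges between them. So the squared difference of the means on the two end layers of the chain of $e$ is at most
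$$\frac{p+1}2\left(\frac1{ks}+\frac1{ls}\right)E_e=\frac{p+1}{\kappa s}\,E_e.$$
Combining this with \eqref{eq:junction} by Cauchy--Schwarz, we get
\begin{equation}\label{eq:ends}
(h(u)-h(v))^2\le\left(\frac{p+1}{\kappa s}+2\Delta^2s\right)E'_e.
\end{equation}

For $x$ in the chain of $e$, set $\tilde h(x)=h(v)$, where $v$ is the nearer end of $e$. A path of length at most $p$ in the chain joins $x$ to $J_v$. Hence $(f(x)-\tilde h(x))^2\le(p+\Delta^2s)E'_e$, and
$$\|f-\tilde h\|^2\le s(p+1)(p+\Delta^2s)\,\mu.$$
Let $\bar h$ be the mean of $h$. Each $v$ is the nearer end for $\Delta s(p+1)/2$ vertices. By \eqref{eq:ends} and the variational characterization of $\mu(\Gamma)$,
$$\|\tilde h-\bar h\|^2\le\frac{\Delta s(p+1)}2\left(\frac{p+1}{\kappa s}+2\Delta^2s\right)\frac\mu{\mu(\Gamma)}.$$
Since $f$ is orthogonal to the constants, $1\le\|f-\bar h\|\le\|f-\tilde h\|+\|\tilde h-\bar h\|$. The lemma follows.
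\end{proof}

\thmAM*
\begin{proof}
As $t\to0$, the number $d/(e^{2t}+1)$ tends to $d/2$. So $4\theta(1-\theta)$ tends to $0$ for even $d$ and to $1$ for odd $d$. In both cases $\Lambda_d(t)^2=d^2-4klt^2+o(t^2)$, that is,
$$\Lambda_d(t)=d-\kappa t^2+o(t^2).$$
Fix $0<\e<1$. For small $\mu$, the choice $t=(1-\e)\sqrt{\mu/\kappa}$ gives $\Lambda_d(t)\ge d-\mu$, and hence $c_d(d-\mu)\le1/t$ by Theorem~\ref{thm:bound}\,(i). Thus the upper limit is at most $\sqrt\kappa$.

For the lower limit, fix $m\ge2$, and let $\Delta=2m+1$ and $\tau=\frac12\log\frac{m+1}m$. Apply Theorem~\ref{thm:bound}\,(ii) in degree $\Delta$, with both parameters equal to $m$. It gives arbitrarily large $\Delta$-regular graphs $\Gamma$ with
$$\mu(\Gamma)\ge\Delta(1-\sech\tau),\qquad\dm(\Gamma)\ge\tfrac1\tau\log|V(\Gamma)|-O(1).$$
Put $B_m=\bigl(2\kappa(1-\sech\tau)\bigr)^{-1/2}+\sqrt s$. Given a small $\mu$, let $p$ be the largest odd integer with $(1+\e)pB_m\le\mu^{-1/2}$. By Lemma~\ref{lem:stretch}, $\mu(\Gamma[p])\ge\mu$ for all these $\Gamma$. Letting $|V(\Gamma)|\to\infty$ in \eqref{eq:stretch}, we get $c_d(d-\mu)\ge p/\tau$. Therefore
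$$\liminf_{\mu\to0^+}\sqrt\mu\;c_d(d-\mu)\ge\frac1{(1+\e)\tau B_m}.$$
As $m\to\infty$, we have $\tau\to0$ and $\tau B_m\to\kappa^{-1/2}$. Since $\e$ is arbitrary, the proof is complete.
\end{proof}

\section{Max diameter versus spectral gap on surfaces}\label{sec:surf}
We begin with the construction, which carries the surgery of Section~\ref{sec:attach} over to covers of a fixed surface. Let $X_0$ be the Bolza surface. We use only that it has genus $2$ and that $\mu(X_0)>\frac14$; in fact $\mu(X_0)>3.8$ \cite{Jenni}.

Suppose that two disjoint simple closed curves cut $X_0$ into a sphere $P$ with four holes. Let $\F$ be the free group with one generator for each curve. An action of $\F$ on a set is described by its {\em Schreier graph} $Y$. This is a directed multigraph in which every vertex has one outgoing and one incoming edge for each generator. Take one copy of $P$, called a {\em tile}, for each vertex, and glue the tiles along the edges of $Y$. This gives a cover $X_Y$ of $X_0$. If $Y$ is finite and connected, the genus of $X_Y$ is $|V(Y)|+1$. The Cayley tree of $\F$ gives a planar cover, which we denote by $Z$.

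Passing to a free quotient by means of Baumslag's lemma, as we do next, is a device used by Louder and Magee \cite{LM}.

\begin{lemma}\label{lem:planar}
For every $0<\nu<\frac14$, the two curves can be chosen so that the spectrum of $Z$ lies in $[\nu,\infty)$.
\end{lemma}
\begin{proof}
Choose $L$ with $\frac14(1+2\pi/L)^{-2}\ge\nu$. Regard $X_0$ as the boundary of the handlebody $T\times[0,1]$, where $T$ is a torus with one hole. Let $\iota:\pi_1(X_0)\to\pi_1(T)$ be the induced map, and $\sigma$ the Dehn twist about $\partial T$. By Baumslag's lemma \cite{Baumslag}, in the form given in \cite{BGSS}, every nontrivial $\gamma\in\pi_1(X_0)$ satisfies $\iota(\sigma^j\gamma)\ne1$ for all large $j$. Only finitely many closed geodesics of $X_0$ are shorter than $L$. So for large $j$, none of them lies in the kernel of $\iota\circ\sigma^j$. Cut $X_0$ along the preimages under $\sigma^j$ of a complete system of two meridians of the handlebody. Then $Z$ is the cover corresponding to this kernel, and every non-contractible closed curve in $Z$ has length at least $L$.

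Let $\Omega\subset Z$ be a compact connected smooth domain with boundary length $\ell$. We claim that its area is at most $(1+2\pi/L)\ell$. We may fill in all complementary discs. If $\Omega$ is then a disc, its area is at most $\ell$ by the isoperimetric inequality in the hyperbolic plane $\mathbb H$.

Otherwise $\Omega$ is planar with $m\ge2$ non-contractible boundary curves, so $\ell\ge mL$. It lifts to $\mathbb H/\pi_1(\Omega)$, which consists of a convex core of area $2\pi(m-2)$ and $m$ funnels. On a funnel, with metric $d\rho^2+\cosh^2\!\rho\,dx^2$, the vector field $\tanh\rho\,\partial_\rho$ has divergence $1$, has length less than $1$, and vanishes at $\rho=0$. By the divergence theorem, the part of $\Omega$ in the funnels has area at most $\ell$. This proves the claim, and Cheeger's inequality finishes the proof.
\end{proof}

We need the strong convergence theorem of Bordenave and Collins \cite{BC}. Let the generators of $\F$ act on $N$ points by independent uniform permutations. Let $\pi_N$ be the resulting representation on the functions with sum zero, and $\pi_\infty$ the regular representation. Then for any finitely many square matrices $a_\gamma$ of the same size,
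\begin{equation}\label{eq:BC}
\Bigl\|\sum_\gamma a_\gamma\otimes\pi_N(\gamma)\Bigr\|\longrightarrow\Bigl\|\sum_\gamma a_\gamma\otimes\pi_\infty(\gamma)\Bigr\|\quad\text{in probability.}
\end{equation}
By finite-rank approximation, the same holds for compact operators $a_\gamma$ on a Hilbert space. The following application uses the method of Hide and Magee \cite{HM}.

\begin{lemma}\label{lem:random}
Let $Z$ be as in Lemma~\ref{lem:planar}, let $0<\e<\nu$, and let $Y$ be the Schreier graph of the random action on $N$ points. Then $\mu(X_Y)\ge\nu-\e$ with probability tending to $1$.
\end{lemma}
\begin{proof}
Let $M$ be the operator that averages the lift of a function to $\mathbb H$ over balls of radius $1$. On any cover of $X_0$, it is a function $h$ of the Laplacian, namely the Selberg transform of its kernel. Here $h(x)$ is a positive average, over $0\le r\le1$, of the spherical function
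$$\frac1\pi\int_0^\pi(\cosh r+\sinh r\cos\omega)^{-1/2+\xi}\,d\omega,\qquad\xi^2=\tfrac14-x.$$
For $r>0$ this is an even, strictly convex function of real $\xi$. For imaginary $\xi$, its absolute value is at most its value at $\xi=0$. So $h$ is positive and strictly decreasing on $[0,\frac14]$, and $|h|\le h(\frac14)$ on $[\frac14,\infty)$. In particular, $M$ has norm at most $h(\nu)$ on $L^2(Z)$.

Write $L^2(X_Y)=L^2(P)\otimes\ell^2(V(Y))$. On the orthogonal complement of the functions lifted from $X_0$, the operator $M$ is a finite sum $\sum_\gamma a_\gamma\otimes\pi_N(\gamma)$. The $a_\gamma$ are integral operators on $L^2(P)$ with bounded kernels, hence compact, and they do not depend on $Y$. The same sum with $\pi_\infty$ is $M$ on $L^2(Z)$. By \eqref{eq:BC}, with probability tending to $1$, the norm of $M$ on this complement is less than $h(\nu-\e)$. All Laplace eigenvalues on the complement then exceed $\nu-\e$. The remaining eigenvalues are those of $X_0$.
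\end{proof}

\thmsurf*
\begin{proof}
{\em The inequality.} Put $t=\sqrt\mu$. Suppose that along a subsequence $\dm(X_j)/\log g_j\to\gamma\in[1/t,\infty]$. We show first that $\gamma=1/t$, and then that $t=\frac12$. We drop the index $j$ and set
$$R=\tfrac12\dm(X),\qquad\tau=\frac{\log g+\sqrt{\log g}}{2R}\longrightarrow\frac1\gamma.$$
The surface contains two disjoint open balls of radius $R$. By the min--max principle, for one of them, say $B=B(x,R)$, the form
$$Q(\psi,\psi')=\int_X\bigl(\langle\nabla\psi,\nabla\psi'\rangle-\mu(X)\psi\psi'\bigr)$$
is positive semidefinite on $H^1_0(B)$.

Let $\rho=\dist(x,\cdot)$, $w=e^{-\tau\rho}$ and $f=\max\{w-e^{-\tau R},0\}$. The area of $X$ is $O(g)$, and $ge^{-2\tau R}=e^{-\sqrt{\log g}}$. So $\|w-f\|\to0$ in $L^2$. The bound on the systole keeps $\|w\|$ bounded away from zero. As $|\nabla f|\le\tau w$,
$$0\le Q(f,f)\le\bigl(\tau^2-\mu+o(1)\bigr)\|w\|^2.$$
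Hence $\gamma=1/t$, which proves the inequality of the theorem. Moreover, $\tau\to t$ and $Q(f,f)=o(\|w\|^2)$.

\medskip
{\em Equality forces $\mu=\frac14$.} We continue with the same subsequence. Fix $\delta>0$ smaller than half of all the injectivity radii, and take a maximal $2\delta$-separated set $\{z_i\}$ in $X$. The discs $B_i=B(z_i,\delta)$ are disjoint, so their number is $O(g)$. The balls $B(z_i,2\delta)$ cover $X$, so $\sum_iw(z_i)^2\ge c\|w\|^2$ for a constant $c>0$. Discard the points with $\rho(z_i)>R-(\log g)^{1/4}$. This changes the sum by $o(1)$, and the remaining discs lie in $B$.

Let $\psi_i$ maximize $Q(f,\psi_i)$ among the functions in $H^1_0(B_i)$ with $\int|\nabla\psi_i|^2\le1$, and write the maximum as $\e_iw(z_i)$. For $\psi=\sum_iw(z_i)\psi_i$ we have
$$Q(f,\psi)=\sum_i\e_iw(z_i)^2,\qquad Q(\psi,\psi)\le\sum_iw(z_i)^2.$$
The Cauchy--Schwarz inequality for $Q$ gives $(\min_i\e_i)^2\sum_iw(z_i)^2\le Q(f,f)$. Thus $\min_i\e_i\to0$.

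On each surface choose a disc $B_i$ attaining this minimum, and identify it with a fixed disc in $\mathbb H$. Along a further subsequence, the $1$-Lipschitz functions $\rho-\rho(z_i)$ converge uniformly to a function $\rho_\infty$. Then $f/w(z_i)$ converges uniformly to $u=e^{-t\rho_\infty}$. Since $\e_i\to0$, we have $\nabla^2u+t^2u=0$ in the sense of distributions, where $\nabla^2=\operatorname{div}\nabla$. So $u$ and $\rho_\infty$ are smooth.

The function $\rho$ decreases at unit speed along a shortest geodesic from any point to $x$. Passing to the limit, we get $|\nabla\rho_\infty|=1$ at all points but at most one, and hence everywhere. The equation for $u$ now becomes $\nabla^2\rho_\infty=2t$. The Hessian of $\rho_\infty$ annihilates $\nabla\rho_\infty$, so its eigenvalues are $0$ and $2t$. Bochner's formula in curvature $-1$ gives
$$0=\tfrac12\nabla^2|\nabla\rho_\infty|^2=|\operatorname{Hess}\rho_\infty|^2+\langle\nabla\rho_\infty,\nabla(\nabla^2\rho_\infty)\rangle-1=4t^2-1.$$
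Therefore $\mu=\frac14$.

\medskip
{\em Equality is attained for $\mu=\frac14$.} Fix $0<\nu<\frac14$ and $0<\e<\nu/2$, and take $P$ and $Z$ from Lemma~\ref{lem:planar}. Let $\delta_0>0$ be the least distance in $P$ between two different boundary curves. Choose an integer $K\ge2$ with $\bigl(\frac\pi{2\delta_0(K-1)}\bigr)^2\le\e$. The constants below depend only on these choices.

Fix $z\in Z$. For a large $R$, let $H$ be the subtree of the Cayley tree formed by the closed tiles that meet the open ball $B(z,R)$. These tiles lie in a ball of radius $R+O(1)$, whose area is $O(e^R)$. So $|V(H)|=O(e^R)$. Take two copies of $H$. For each generator, they lack equally many outgoing and incoming edges.

Let $C$ be a large constant. Choose a Schreier graph $Y$ on $\lceil Ce^R\rceil$ vertices with $\mu(X_Y)\ge\nu-\e$ in which at least half of the edges of each label are $K$-good. It exists by Lemma~\ref{lem:random}, since the expected number of cycles of any fixed length in the random Schreier graph is bounded. For each generator, select as many good edges with that label as there are missing outgoing edges in the copies of $H$. We can do so with all selected edges at pairwise distance at least $2K+2$.

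Replace each selected edge $x\to y$ by two edges with the same label. One goes from $x$ to a vertex of the copies of $H$ that lacks such an incoming edge. The other goes to $y$ from a vertex that lacks such an outgoing edge. The result is a Schreier graph $G$ with $O(e^R)$ vertices.

Define $r$ on $V(G)$ as in the proof of Theorem~\ref{thm:attach}, and let $W\subset X_G$ be the union of the tiles with $r=0$. Put
$$\alpha=\frac\pi2\min\left\{\frac{\dist(\cdot,W)}{\delta_0(K-1)},1\right\}.$$
Then $|\nabla\alpha|^2\le\e$. A path from $W$ to a tile with $r\ge K$ crosses at least $K-1$ tiles from one boundary curve to another. So $\alpha=\pi/2$ on all tiles with $r\ge K$.

Let $f\in H^1(X_G)$. The function $f\cos\alpha$ is supported on the tiles with $r<K$. These form two labeled trees, each of which embeds in the Cayley tree. By Lemma~\ref{lem:planar},
$$\int|\nabla(f\cos\alpha)|^2\ge\nu\int f^2\cos^2\alpha.$$
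The function $f\sin\alpha$ vanishes on $W$, so it may be regarded as a function on $X_Y$. If its integral is zero, then
$$\int|\nabla(f\sin\alpha)|^2\ge(\nu-\e)\int f^2\sin^2\alpha.$$
The two integrands on the left add up to $|\nabla f|^2+f^2|\nabla\alpha|^2$. By the min--max principle, $\mu(X_G)\ge\nu-2\e>0$. In particular, $X_G$ is connected.

The open balls of radius $R$ about the two copies of $z$ stay inside the tiles of the respective copies of $H$. Hence $\dm(X_G)\ge2R\ge2\log g-O(1)$, where $g$ is the genus of $X_G$. The systole of $X_G$ is at least that of $X_0$.

Now let $\nu\to\frac14$ and $\e\to0$, taking $R$ large enough at each step. We obtain covers $X_j$ of $X_0$ with $g_j\to\infty$, $\liminf\mu(X_j)\ge\frac14$ and $\liminf\dm(X_j)/\log g_j\ge2$. By Huber's theorem, $\mu(X_j)\to\frac14$. By the first part of the proof, $\dm(X_j)/\log g_j\to2$.
\end{proof}

Our results decide where the classical bounds are sharp. They do not give the optimal constant for surfaces with $\mu<\frac14$, and they give the exact value of $c_d(\lambda)$ only at the points of Theorem~\ref{thm:bound}\,(ii). For the other values of $\lambda$ we expect the following.

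\begin{conjecture}\rm
For every $d\ge3$ and $2\sqrt{d-1}<\lambda<d$, the ratio $D_d(n,\lambda)/\log n$ converges as $n\to\infty$, and its limit is a continuous function of $\lambda$.
\end{conjecture}

\end{document}
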